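\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\Gm}{\Gamma}
\newcommand{\Lm}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Tht}{\Theta}
\newcommand{\qi}{\mathfrak{q}}
\newcommand{\mxi}{\mathfrak{m}}
\newcommand{\ot}{\otimes}
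\newcommand{\sse}{\subseteq}
\newcommand{\xra}{\xrightarrow}
\newcommand{\psb}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Integral character theory for generalised group cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $G$ be a finite group, and let $E$ be a Morava $E$-theory of height
$n$ at a prime $p$.  The purpose of this paper is to describe the ring
$E^0BG$, with nothing inverted, in terms of ordinary characters and the
formal group of $E$.  Hopkins, Kuhn and Ravenel~\cite{HKR} attach to
each element of $E^0BG$ a class function $f(g_1,\ldots,g_n)$ of $n$
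commuting elements of $p$-power order, and in this way they determine
$\Q\ot E^0BG$.  This leaves the question which Brauer answered for
classical characters: which class functions actually occur?
Strickland~\cite{StChern} approached the integral structure from the
other side, by building a ring $C(E,G)$ from the Chern classes of
representations of $G$.  His map $C(E,G)\to E^0BG$ is an isomorphism in
several cases, but it can fail to be one even rationally, for instance
when $G=\Sigma_6$.

We answer the question by three conditions.  The function $f$ should be
Galois equivariant, and its values should be integral over $E^0$.  In
addition, for fixed $g_2,\ldots,g_n$ it should be a linear combination
of ordinary characters of the centraliser of these elements, with
coefficients that are integral at $p$.  Write $B(G)$ for the ring of
such functions.  Our main result (Theorem~\ref{thm-main}) is that
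\[ E^0BG = B(G) \]
whenever $K(n)^*BG$ is concentrated in even degrees.  This gives a
uniform algebraic description, at all heights and primes, of the
$E$-cohomology ring of every group that is good in the sense
of~\cite{HKR}.  For an arbitrary finite group we prove that $B(G)$ is
the double dual of $E^0BG$ over $E^0$, and that the kernel and cokernel
of the map $E^0BG\to B(G)$ are killed by a power of the ideal
$(p,u_1)$.  We do not compute these error terms, but we show that they
do not always vanish.  There is also a global form of the result at
height two (Theorem~\ref{thm-tmf}).  After inverting $6$, and up to a
finite kernel and cokernel in each degree, equivariant topological
modular forms are the same as systems of modular forms of the kind met
in generalised moonshine, with virtual characters as Fourier
coefficients.

The closest earlier work is the transchromatic character theory of
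Stapleton~\cite{Sta}, with its developments by Barthel and
Stapleton~\cite{BS} and by Lurie~\cite{Lu}; see also the stratification
studied by Greenlees and Strickland~\cite{GS}.  That theory expresses
$E^*BG$, after a flat base change which inverts $u_1$, in terms of the
height one cohomology of centralisers.  Our local results
(Propositions~\ref{prop-sandwich} and~\ref{prop-torsion}) are an
explicit version of this, proved by a different method that also shows
that transfers of Chern classes give generators.  The method uses
Strickland's inner product~\cite{StDual}, and it imitates the classical
deduction of Brauer's characterisation of characters from his induction
theorem.  We then recover $E^0BG$ itself, and so the Morava $K$-theory
at height $n$, from this information at heights zero and one.  The
principle that a free module is determined in codimension one is
familiar in topology from the Hattori--Stong theorem and the
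Chang--Skjelbred lemma~\cite{CS}.

After fixing notation in Section~\ref{sec-notation}, we recall the
rational theory and the inner product in Section~\ref{sec-rational}.
In Section~\ref{sec-valuation} we examine the torsion points of the
formal group over certain valuation rings.  This allows us to define
$B(G)$ and state the main theorem in Section~\ref{sec-main}.  The proof
occupies Section~\ref{sec-chern}, which treats $E^0BG$ modulo torsion,
and Section~\ref{sec-torsion}, which bounds the torsion.  In
Section~\ref{sec-even} we combine the theorem with an argument of Kriz
to decide from character theory whether all subgroups of a given
$p$-group have even Morava $K$-theory.  In Section~\ref{sec-two} we
show that at height two the evenness hypothesis is sharp for classes of
$p$-groups closed under subgroups.  The application to elliptic
cohomology is in Section~\ref{sec-elliptic}.

\section{Notation and conventions}\label{sec-notation}

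Let $E$ be the Morava $E$-theory of a formal group of height $n\geq 1$
over a perfect field $k$ of characteristic $p$.  Thus
$E^0=W(k)\psb{u_1,\ldots,u_{n-1}}$ is a regular local ring of dimension
$n$, with maximal ideal $\mxi$.  We write $\GG$ for the formal group of
$E$, and choose a coordinate $x$ such that
\[ [p](x)=u_1x^p \pmod{p,\;x^{p+1}}. \]
If $n=1$ we take this as the definition of $u_1$, which is then a unit.
Put $I=(p,u_1)$, and note that no prime of codimension one contains
$I$.  For an $E^0$-module $M$ we put $M^\vee=\Hom_{E^0}(M,E^0)$.

Let $L_0$ be the field of fractions of $E^0$, let $L$ be an algebraic
closure of $L_0$, and put $\Gm=\Gal(L/L_0)$.  We fix an embedding in
$L$ of the field of complex algebraic numbers, so that complex roots of
unity and the values of ordinary characters lie in $L$.

A \emph{$p$-element} of $G$ is one whose order is a power of $p$, and a
\emph{$p'$-element} is one whose order is prime to $p$.  We write
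$Z(-)$ for the centraliser in $G$ of a list of elements or of the image
of a homomorphism, and $R(G)$ for the complex representation ring.

The modules $E^0BG$ and $E^1BG$ are finitely generated over
$E^0$~\cite[Corollary 4.4]{GS}.  We call $G$ \emph{even} if $K(n)^*BG$
vanishes in odd degrees.  It is standard that this holds if and only if
$E^1BG=0$ and $E^0BG$ is free (see~\cite[Section 8]{HS}).  The even
groups include Abelian groups, iterated wreath products of groups of
order $p$, symmetric groups~\cite{HKR,Hu}, the groups $GL_d(\F_q)$ with
$q$ prime to $p$~\cite{Ta}, and the groups of order $p^3$~\cite{TY} or
$32$~\cite{Sch}.  Products of even groups are even, and so is any group
with an even Sylow $p$-subgroup.  On the other hand, Kriz and
Lee~\cite{Kr,KL} proved that the Sylow $p$-subgroup of $GL_4(\F_p)$ is
not even when $p>2$ and $n\geq 2$.

\section{Rational character theory}\label{sec-rational}

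Let $w_m(x)$ be the Weierstrass polynomial of $[p^m](x)$, so that
$\GG(m)=\spec(E^0[x]/w_m(x))$ is a finite flat group scheme of degree
$p^{mn}$.  We put
\[ \Tht(m)=\GG(m)(L), \qquad
   \Tht=\bigcup_m\Tht(m)\simeq(\Q_p/\Z_p)^n, \qquad
   \Tht^*=\Hom(\Tht,S^1)\simeq\Z_p^n.
\]
Each $a\in\Tht$ has a coordinate $x(a)\in L$, which is integral over
$E^0$.  We can also regard $a$ as a one-dimensional representation of
$\Tht^*$.

Let $\Om(G)$ be the set of conjugacy classes of homomorphisms
$\Tht^*\to G$, and let $F(G)$ be the ring of all functions
$\Om(G)\to L$.  The group $\Gm$ acts on $\Tht$ and therefore on
$\Om(G)$.  We write $F(G)^\Gm$ for the ring of equivariant functions.
The following is contained in~\cite[Theorems C and D]{HKR} and the
construction of the character map given there.

\begin{theorem}[Hopkins--Kuhn--Ravenel]\label{thm-HKR}
 There is a natural map $\tau\colon E^0BG\to F(G)^\Gm$ of
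 $E^0$-algebras with the following properties.
 \begin{itemize}
  \item[(a)] It induces an isomorphism $L\ot_{E^0}E^0BG\to F(G)$.
   Moreover, $L\ot_{E^0}E^1BG=0$.
  \item[(b)] If $V$ is a representation of $G$ and
   $\al\colon\Tht^*\to G$ satisfies $\al^*V=a_1\oplus\ldots\oplus a_d$
   with $a_i\in\Tht$, then $\tau(c_j(V))(\al)$ is the $j$'th elementary
   symmetric function of $x(a_1),\ldots,x(a_d)$.
  \item[(c)] If $H\leq G$ and $u\in E^0BH$ then
   $\tau(\tr_H^Gu)(\al)=\sum_{sH}\tau(u)(s^{-1}\al s)$, where the sum
   is over the cosets $sH$ for which $s^{-1}\al s$ has image in $H$.
 \end{itemize}
\end{theorem}

In particular, the kernel of $\tau$ is the torsion submodule of
$E^0BG$.  We define a nondegenerate symmetric bilinear form on $F(G)$
by
\[ \ip{f}{f'}=\frac{1}{|G|}\sum_{\al\colon\Tht^*\to G}f(\al)f'(\al). \]

\begin{theorem}[Strickland]\label{thm-duality}
 The $E$-module spectrum $E^{BG_+}$ is equivalent to its own $E$-linear
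 dual, and the resulting pairing on $E^0BG$ is
 $(u,u')\mapsto\ip{\tau u}{\tau u'}$.  In particular, we have
 $\ip{\tau u}{\tau u'}\in E^0$.
\end{theorem}

This comes from~\cite[Sections 8--10]{StDual}.  The pairing constructed
there is $\ep(uu')$, where $\ep\colon E^0BG\to E^0$ satisfies
$(\ep\ot 1)(\tr_G^{G\times G}1)=1$.  To see that this agrees with our
formula, note that the character of $\tr_G^{G\times G}1$ has value
$|Z(\al)|$ at $(\al,\al')$ if $\al$ and $\al'$ are conjugate, and value
zero otherwise.  This forces
$\ep(u)=\sum_{[\al]\in\Om(G)}\tau(u)(\al)/|Z(\al)|$.

\section{Valuation rings}\label{sec-valuation}

\begin{definition}
 A valuation ring $\CO$ of $L$ is \emph{ordinary} if it contains $E^0$
 and at least one of $p$ and $u_1$ is a unit in $\CO$.  Its
 \emph{centre} is the intersection of its maximal ideal with $E^0$.
\end{definition}

Every local subring of $L$ is dominated by a valuation ring of $L$, so
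every prime $\qi$ of $E^0$ that does not contain $I$ is the centre of
an ordinary valuation ring $\CO$.  If $\qi$ has codimension one then
$E^0_\qi$ is a discrete valuation ring, and so $\CO\cap L_0=E^0_\qi$.

Fix an ordinary valuation ring $\CO$.  Monic polynomials over $\CO$
split into linear factors, so $\CO$ is Henselian with algebraically
closed residue field, and $\Tht(m)=\GG(m)(\CO)$.  Let $\Tht_0\leq\Tht$
be the kernel of reduction to the residue field, which consists of
those $a$ for which $x(a)$ is not a unit in $\CO$.

\begin{lemma}\label{lem-split}
 If $p$ is a unit in $\CO$ then $\Tht_0=0$, and otherwise
 $\Tht_0\simeq\Q_p/\Z_p$.  We may therefore choose a splitting
 $\Tht=\Tht_0\oplus\Tht_1$ and an element $z\in\Tht^*$ with kernel
 $\Tht_1$.  For $b\in\Tht_1$, let $e_b\colon\Tht\to\{0,1\}$ be the
 characteristic function of $\Tht_0+b$.  Then for all $m$, each of the
 functions $z$ and $e_b$ agrees on $\Tht(m)$ with a polynomial in $x$
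 over $\CO$.
\end{lemma}
\begin{proof}
 If $p$ is a unit then $\GG(m)$ is \'etale over $\CO$, and hence
 constant.  Thus $\Tht_0=0$, and every function $\Tht(m)\to\CO$ is a
 polynomial in $x$ over $\CO$.

 Suppose instead that $p$ is not a unit, so $u_1$ is a unit.  Modulo
 $p$, the lowest term of $[p^m](x)$ is a power of $u_1$ times
 $x^{p^m}$, and the same holds for $w_m(x)$ up to a unit of $E^0$.
 Thus zero is a root of $w_m$ of multiplicity exactly $p^m$ over the
 residue field of $\CO$.  Let $\GG_0(m)$ be the identity component of
 $\GG(m)$ over $\CO$.  It is a finite flat subgroup of degree $p^m$,
 and its group of $\CO$-points is $\Tht_0\cap\Tht(m)$.  Over the
 residue field these subgroups form a connected $p$-divisible group of
 height one, which must be $\mu_{p^\infty}$.  The Cartier dual of
 $\GG_0(m)$ therefore has special fibre $\Z/p^m$, so it is \'etale over
 $\CO$, and so it is constant.  This shows that
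 $\GG_0(m)\simeq\mu_{p^m}$, and it follows that
 $\Tht_0\simeq\Q_p/\Z_p$.

 It also follows that the character $z$ of $\Tht_0\cap\Tht(m)$ is
 induced by a regular function on $\GG_0(m)$.  As $w_m$ splits over
 $\CO$, every component of $\GG(m)$ has an $\CO$-point, so $\GG(m)$ is
 the disjoint union of the translates $\GG_0(m)+b$ for
 $b\in\Tht_1\cap\Tht(m)$.  Thus $z$ and $e_b$ are induced by regular
 functions on $\GG(m)$ over $\CO$, that is, by elements of
 $\CO[x]/w_m(x)$.
\end{proof}

We make a choice of $\Tht_1$ and $z$, and identify $\Tht_1^*$ with the
annihilator of $\Tht_0$.  Then $\Tht^*$ is the product of $\Tht_1^*$
and the closed subgroup generated by $z$.  A homomorphism
$\al\colon\Tht^*\to G$ is therefore the same as a pair $(g,\bt)$, where
$\bt\colon\Tht_1^*\to G$ is the restriction of $\al$ and $g=\al(z)$.
For given $\bt$ we write $P(\bt)$ for the set of possible values of
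$g$.  This is $\{1\}$ if $p$ is a unit in $\CO$, and otherwise it is
the set of all $p$-elements of $Z(\bt)$.

\begin{definition}
 We let $\Lm_\CO(G)$ be the set of functions $f\in F(G)$ such that for
 each $\bt$, the function $g\mapsto f(g,\bt)$ on $P(\bt)$ is the
 restriction of an $\CO$-linear combination of characters of $Z(\bt)$.
\end{definition}

If $p$ is a unit, this is just the set of $\CO$-valued functions.  In
either case $\Lm_\CO(G)$ is spanned over $\CO$ by functions
$\dl_{\bt,\psi}$, where $\psi$ runs over the irreducible characters of
$Z(\bt)$.  Here $\dl_{\bt,\psi}$ is the unique class function with
$\dl_{\bt,\psi}(g,\bt)=\psi(g)$ that vanishes at $(g,\bt')$ whenever
$\bt'$ is not conjugate to $\bt$.

\section{Integral characters}\label{sec-main}

Choose a valuation ring $\CO_p$ of $L$ that dominates $E^0_{(p)}$.
Choose $\Tht_1$ and $z$ as in Lemma~\ref{lem-split}, and complete $z$
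to a basis of $\Tht^*$ by appending a basis of $\Tht_1^*$.  This
identifies homomorphisms $\Tht^*\to G$ with lists $(g_1,\ldots,g_n)$ of
commuting $p$-elements.

\begin{definition}\label{defn-B}
 We let $B(G)$ be the ring of functions $f\in F(G)$ satisfying the
 following conditions.
 \begin{enumerate}
  \item $f$ is $\Gm$-equivariant.
  \item The values of $f$ are integral over $E^0$.
  \item For all commuting $p$-elements $g_2,\ldots,g_n$, the function
   $g\mapsto f(g,g_2,\ldots,g_n)$ on the $p$-elements of
   $Z(g_2,\ldots,g_n)$ is the restriction of an $\CO_p$-linear
   combination of characters of that group.
 \end{enumerate}
\end{definition}

\begin{remark}\label{rem-congruence}
 Condition~(3) says that $f\in\Lm_{\CO_p}(G)$.
 Proposition~\ref{prop-sandwich} will show that it is equivalent to the
 finite list of congruences
 \[ \sum_g f(g,g_2,\ldots,g_n)\,\psi(g) = 0 \pmod{|Z|\,\CO_p}, \]
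 where $Z=Z(g_2,\ldots,g_n)$, the sum is over the $p$-elements of $Z$,
 and $\psi$ is an irreducible character of $Z$.
\end{remark}

\begin{theorem}\label{thm-main}
 Let $G$ be any finite group.
 \begin{itemize}
  \item[(a)] The map $\tau$ takes values in $B(G)$, and it induces an
   isomorphism $(E^0BG)^{\vee\vee}\simeq B(G)$.  The inner product
   gives an isomorphism $B(G)\simeq B(G)^\vee$.
  \item[(b)] A function $f\in F(G)$ lies in $B(G)$ if and only if
   \[ \frac{1}{|H|}\sum_{\al\colon\Tht^*\to H}f(\al)\,\tau(c)(\al)
       \in E^0
   \]
   for all $H\leq G$ and all monomials $c$ in the Chern classes of
   representations of $H$.
  \item[(c)] The kernel and cokernel of $\tau\colon E^0BG\to B(G)$ are
   killed by a power of $I$, and so is $E^1BG$.
  \item[(d)] If $G$ is even then $\tau\colon E^0BG\to B(G)$ is an
   isomorphism of rings.  More generally, for $n>1$ it is an
   isomorphism if and only if $p,u_1$ is a regular sequence on $E^0BG$.
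 \end{itemize}
\end{theorem}

Parts~(a) and~(b) are proved in Section~\ref{sec-chern}, and parts~(c)
and~(d) in Section~\ref{sec-torsion}.  Part~(b) shows that $B(G)$ does
not depend on our choices.  Note also that for even groups the theorem
identifies the degree zero part of the $2$-periodic Morava $K$-theory
of $BG$ with $B(G)/\mxi B(G)$.

\begin{example}
 Let $G$ be non-Abelian of order $p^3$, and let $A_0,\ldots,A_p$ be its
 subgroups of index $p$.  Then a function $f\in F(G)$ comes from
 $E^0BG$ if and only if its restriction to each $A_i$ comes from
 $E^0BA_i$, and
 \[ \sum_{g\in G}f(g,g_2,\ldots,g_n)\,\lm(g)=0 \pmod{p^3\CO_p} \]
 whenever $g_2,\ldots,g_n$ are central and $\lm$ is a character of
 degree one.  Indeed, every list of commuting elements lies in some
 $A_i$, every proper centraliser is one of the $A_i$, and the remaining
 irreducible characters of $G$ are induced from $A_0$.  Thus all the
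 other conditions in Definition~\ref{defn-B} and
 Remark~\ref{rem-congruence} can be checked on the subgroups $A_i$.
 The displayed congruences cannot be omitted: the function
 $\tau(\tr_1^G1)/p$ restricts to $\tau(\tr_1^{A_i}1)$ on each $A_i$,
 but it does not satisfy them.
\end{example}

\section{Transfers of Chern classes}\label{sec-chern}

Let $A(G)\leq F(G)^\Gm$ be the image of $\tau$.  Let $T(G)\leq A(G)$ be
the $E^0$-submodule spanned by the functions $\tau(\tr_H^Gc)$, with $H$
and $c$ as in Theorem~\ref{thm-main}(b).  Let $\CO$ be any ordinary
valuation ring.  We write $\CO T(G)$ and $\CO A(G)$ for the
$\CO$-linear spans of these modules in $F(G)$.

\begin{lemma}\label{lem-induction}
 Each function $\dl_{\bt,\psi}$ lies in $\CO T(G)$.
\end{lemma}
\begin{proof}
 Put $Z=Z(\bt)$, so that the image of $\bt$ is a central subgroup of
 $Z$.  Let $S\leq F(Z)$ be the $\CO$-algebra generated by the
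 characters of all Chern classes of representations of $Z$.  Choose $m$
 such that $g^{p^m}=1$ for all $p$-elements $g$ of $G$.

 Let $V$ be a representation of $Z$.  Given
 $\al=(g,\bt')\colon\Tht^*\to Z$, we write
 $\al^*V=a_1\oplus\ldots\oplus a_d$ with $a_i\in\Tht(m)$, and for
 $b\in\Tht_1$ we put
 \[ t_V(\al)=\sum_iz(a_i), \qquad e_{V,b}(\al)=\prod_ie_b(a_i). \]
 By Lemma~\ref{lem-split}, these are given by symmetric polynomials in
 $x(a_1),\ldots,x(a_d)$ whose coefficients lie in $\CO$ and do not
 depend on $\al$.  Theorem~\ref{thm-HKR}(b) therefore shows that $t_V$
 and $e_{V,b}$ lie in $S$.  The numbers $z(a_i)$ are the eigenvalues of
 $g=\al(z)$ on $V$, so $t_V(g,\bt')=\chi_V(g)$.  Similarly,
 $e_{V,b}(g,\bt')$ is one if $\Tht_1^*$ acts on $V$ via $\bt'$ by the
 scalar character $b$, and it is zero otherwise.

 If $V$ is irreducible, then Schur's lemma shows that $\Tht_1^*$ acts
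 on $V$ via $\bt$ by a scalar character $b(V)\in\Tht_1$.  Let $e\in S$
 be the product of the functions $e_{V,b(V)}$ over all irreducibles
 $V$.  Elements of $Z$ are determined by their action on the
 irreducibles, so $e(g,\bt')$ is one if $\bt'=\bt$ and zero otherwise.

 Now take $V$ to have character $\psi$, and apply the transfer formula
 of Theorem~\ref{thm-HKR}(c) to the function $e\,t_V\in S$.  The result
 lies in $\CO T(G)$.  A coset $sZ$ can only contribute to its value at
 $(g,\bt')$ if $s^{-1}\bt's=\bt$.  The value is thus zero unless $\bt'$
 is conjugate to $\bt$.  If $\bt'=\bt$ then only the identity coset
 contributes, and it gives $\psi(g)$.  The transfer is therefore equal
 to $\dl_{\bt,\psi}$.
\end{proof}

For an $\CO$-submodule $M\leq F(G)$ we put
$M^\perp=\{f\in F(G)\mid\ip{f}{M}\sse\CO\}$.

\begin{proposition}\label{prop-sandwich}
 We have $\CO T(G)=\CO A(G)=\Lm_\CO(G)=\Lm_\CO(G)^\perp$.
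\end{proposition}
\begin{proof}
 Write $\Lm=\Lm_\CO(G)$.  For any $f\in F(G)$ we have
 \[ \ip{f}{\dl_{\bt,\psi}} =
     \frac{1}{|Z(\bt)|}\sum_{g\in P(\bt)}f(g,\bt)\psi(g).
 \]
 Extend $f(-,\bt)$ by zero to a class function on $Z(\bt)$.  The right
 hand side is then the coefficient of $\overline{\psi}$ in the
 expansion of this function in irreducible characters.  If
 $f\in\Lm^\perp$ then all these coefficients lie in $\CO$, and so
 $f\in\Lm$.  We now have a chain of inclusions
 \[ \Lm^\perp \sse \Lm \sse \CO T(G) \sse \CO A(G) \sse
    (\CO A(G))^\perp \sse \Lm^\perp.
 \]
 The second is Lemma~\ref{lem-induction}, the fourth is
 Theorem~\ref{thm-duality}, and the last follows from the second and
 third.  All the terms are therefore equal.
\end{proof}

Next, let $M\leq F(G)^\Gm$ be a finitely generated $E^0$-submodule that
spans $F(G)$ over $L$, such as $T(G)$ or $A(G)$.  We put
\[ M^\#=\{f\in F(G)\mid\ip{f}{M}\sse E^0\}. \]
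As the inner product is nondegenerate and compatible with $\Gm$, this
is contained in $F(G)^\Gm$ and is isomorphic to $M^\vee$.

\begin{corollary}\label{cor-local}
 If $\CO$ has centre $\qi$, then $T(G)_\qi=A(G)_\qi=(T(G)^\#)_\qi$.
 This module is free over $E^0_\qi$, and the natural map
 $\CO\ot_{E^0}A(G)\to\Lm_\CO(G)$ is an isomorphism.
\end{corollary}
\begin{proof}
 The module $\Lm_\CO(G)=\CO T(G)$ is finitely generated and
 torsion-free over a valuation ring, so it is free.  By Nakayama's
 lemma it has a basis $t_1,\ldots,t_r$ contained in $T(G)$, and this is
 also a basis for $F(G)$ over $L$.  The matrix $\ip{t_i}{t_j}$ has
 entries in $E^0$.  It is invertible over $\CO$ by the proposition, so
 its determinant is not in $\qi$, so it is invertible over $E^0_\qi$.
 It follows that $T(G)^\#$ is contained in the $E^0_\qi$-span of the
 elements $t_i$.  As $T(G)\leq A(G)\leq T(G)^\#$, all the claims
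 follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(a) and (b)]
 Suppose that $f\in T(G)^\#$.  Then $f$ is equivariant, and
 Proposition~\ref{prop-sandwich} shows that $f\in\Lm_\CO(G)$ for every
 ordinary $\CO$.  Taking $\CO=\CO_p$ gives condition~(3) of
 Definition~\ref{defn-B}.  If $\qi$ has codimension one then all the
 valuation rings of $L$ containing $E^0_\qi$ are ordinary.  They
 therefore contain the values of $f$, so these values are integral over
 $E^0_\qi$.  Their minimal polynomials thus have coefficients in
 $\bigcap_\qi E^0_\qi=E^0$, which gives condition~(2).  We conclude
 that $A(G)\leq T(G)^\#\leq B(G)$.

 Conversely, suppose that $f,f'\in B(G)$.  Then $\ip{f}{f'}\in L_0$ by
 condition~(1).  Given $\qi$ of codimension one, choose $\CO$ with
 centre $\qi$, taking $\CO=\CO_p$ if $\qi=(p)$.  Both functions lie in
 $\Lm_\CO(G)$, by condition~(3) if $\qi=(p)$ and by condition~(2)
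 otherwise.  Proposition~\ref{prop-sandwich} gives
 $\ip{f}{f'}\in\CO\cap L_0=E^0_\qi$.  This holds for all $\qi$, so
 $\ip{f}{f'}\in E^0$.  As $T(G)\leq A(G)\leq B(G)$, we deduce that
 \[ B(G)=T(G)^\#=A(G)^\#=B(G)^\#. \]
 The first equation is part~(b), because Theorem~\ref{thm-HKR}(c)
 implies that transfer is adjoint to restriction.  The others show that
 $B(G)$ is self-dual and equal to $A(G)^{\#\#}=A(G)^{\vee\vee}$.  This
 is the same as $(E^0BG)^{\vee\vee}$, because $\ker(\tau)$ is a torsion
 module.
\end{proof}

\section{The torsion submodule}\label{sec-torsion}

Suppose that $H$ is a normal subgroup of index $p$ in $G$, and put
$C=G/H$.  Choose a homomorphism $G\to S^1$ with kernel $H$.  Let
$e_H\in E^0BG$ be its Euler class, and let $Y\to BG$ be the associated
circle bundle.  Then $Y=(EG/H\times S^1)/C$ is the mapping torus of a
generator $\sg$ of $C$ acting on $BH=EG/H$.  For any $E$-module
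spectrum $D$ we therefore have Wang and Gysin exact sequences
\begin{gather}
 0 \to (D^0BH)_C \to D^1Y \to D^1BH, \label{eq-wang} \\
 D^1BG \xra{e_H} D^1BG \to D^1Y \to D^0BG \xra{e_H} D^0BG.
 \label{eq-gysin}
\end{gather}
Here $M_C$ denotes the module of coinvariants $M/(1-\sg)M$.

\begin{proposition}\label{prop-torsion}
 If $\qi$ does not contain $I$, then for every finite group $G$ the
 module $(E^1BG)_\qi$ is zero and $(E^0BG)_\qi$ is torsion-free.
\end{proposition}
\begin{proof}
 By a transfer argument we may assume that $G$ is a $p$-group, and we
 use induction on its order.  Abelian groups are even, so we may also
 assume that $G$ is not Abelian.

 Let $H$ be a maximal subgroup, put $M=E^0BH$, and choose $\CO$ with
 centre $\qi$.  By the induction hypothesis and
 Corollary~\ref{cor-local}, we have $\CO\ot M=\Lm_\CO(H)$.  This module
 has a basis that is permuted by $C$.  Indeed, if $p$ is a unit in
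 $\CO$ we can take the characteristic functions of the points of
 $\Om(H)$.  Otherwise we take the distinct functions $\dl_{\bt,\psi}$
 for $H$, which are independent because every element of $H$ is a
 $p$-element.  It follows that $\CO\ot M_C$ is free over $\CO$.  The
 dimension of the fibre of $M_C$ at $\qi$ is thus the same as the rank
 of $M_C$, and so $(M_C)_\qi$ is free.

 We also have $(E^1BH)_\qi=0$ by induction, so~\eqref{eq-wang} shows
 that $(E^1Y)_\qi$ is free.  As $E^1BG$ is a torsion module, the map
 $(E^1BG)_\qi\to(E^1Y)_\qi$ is zero.  We see from~\eqref{eq-gysin} that
 $e_H$ acts surjectively on $(E^1BG)_\qi$.  We also see that its kernel
 on $(E^0BG)_\qi$ is free, so it acts injectively on the torsion
 submodule.

 Let $e$ be the product of the classes $e_H$ for all maximal subgroups
 $H$.  It will now suffice to show that $e$ is nilpotent, for which
 there is a standard argument.  Let $V$ be an irreducible
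 representation of dimension greater than one.  The projective space
 $PV$ is a finite $G$-complex whose isotropy groups are proper, and $e$
 restricts to zero on every proper subgroup.  By induction over the
 skeleta, $e$ is nilpotent in $E^0(EG\times_GPV)$.  This ring contains
 $E^0BG$, by the projective bundle theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(c) and (d)]
 The three modules in~(c) are finitely generated.  By
 Corollary~\ref{cor-local} and Proposition~\ref{prop-torsion}, they
 vanish at every prime not containing $I$, so they are killed by a
 power of $I$.

 If $G$ is even then $E^0BG$ is free, so $\tau$ is an isomorphism
 by~(a).  Now let $G$ be arbitrary and $n>1$.  The sequence $p,u_1$ is
 regular on $B(G)\simeq A(G)^\vee$, because this module is torsion-free
 and its reduction mod $p$ embeds in $\Hom(A(G),E^0/p)$.  Conversely,
 suppose that the sequence is regular on $E^0BG$.  Then $\tau$ is
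 injective by~(c).  If it were not surjective, then~(c) would give an
 element $f\in B(G)\setminus A(G)$ with $pf,u_1f\in A(G)$.  The
 relation $u_1(pf)=p(u_1f)$ would then force $pf\in pA(G)$, and so
 $f\in A(G)$, which is a contradiction.
\end{proof}

\begin{remark}
 The same two results show that for every finite group, the quotient of
 $E^*BG$ by the span of the transfers of monomials in Chern classes is
 killed by a power of $I$.
\end{remark}

\section{A criterion for evenness}\label{sec-even}

Theorem~\ref{thm-main}(d) has a topological hypothesis.  For the
subgroups of a $p$-group taken together, we can replace it by a
condition that involves only characters.

\begin{theorem}\label{thm-criterion}
 Let $P$ be a finite $p$-group.  Then all subgroups of $P$ are even if
 and only if $B(H)_{G/H}$ is a free $E^0$-module for all $H<G\leq P$
 with $|G/H|=p$.
\end{theorem}

This follows by induction on the order from Theorem~\ref{thm-main}(d)
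and the next lemma.  The lemma is a variant of a criterion of
Kriz~\cite{Kr} for integral Morava $K$-theory.

\begin{lemma}\label{lem-Kriz}
 Let $H$ be an even normal subgroup of index $p$ in $G$, and put
 $M=E^0BH$ and $C=G/H$.  Then $G$ is even if and only if $M_C$ is free.
\end{lemma}
\begin{proof}
 For $0\leq j<n$, let $D_j$ be the $E$-module spectrum
 $E/(u_1,\ldots,u_j)$.  Then $D_j^1BH=0$, and $D_j^0BH$ is the module
 $M_j=M/(u_1,\ldots,u_j)$.

 Suppose that $G$ is even.  By~\eqref{eq-wang} and~\eqref{eq-gysin},
 the module $(M_{n-1})_C=M_C/(u_1,\ldots,u_{n-1})$ embeds in
 $D_{n-1}^0BG$, so it is free over $W(k)$.  The module $M_C[1/p]$ is a
 summand of $M[1/p]$, so it is projective over $E^0[1/p]$, of rank $r$
 say.  It follows that $(M_{n-1})_C$ has rank $r$ over $W(k)$.  Thus
 $M_C$ has rank $r$ and is generated by $r$ elements, so it is free.

 Suppose instead that $M_C$ is free.  For odd $s$, the group
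 $H^s(C;M_j)$ is the kernel of the norm map $(M_j)_C\to M_j$.  It is
 killed by $p$, and $(M_j)_C$ has no $p$-torsion, so it is zero.  The
 spectral sequence $H^*(C;D_j^*BH)\Longrightarrow D_j^*BG$ is therefore
 concentrated in even total degrees, and $D_j^1BG=0$ for all $j$.  The
 long exact sequences relating $D_j$ to $D_{j+1}$ now show that
 $u_1,\ldots,u_{n-1}$ is a regular sequence on $E^0BG$, so this module
 has projective dimension at most one.  The universal coefficient
 spectral sequence for the dual of $E^{BG_+}$ thus collapses, and
 Theorem~\ref{thm-duality} gives
 \[ \Ext^1_{E^0}(E^0BG,E^0)\simeq E^1BG=0. \]
 Together with the bound on the projective dimension, this implies that
 $E^0BG$ is free.
\end{proof}

\section{The height two case}\label{sec-two}

In this section we take $n=2$.  Then $I=\mxi$, so the modules in
Theorem~\ref{thm-main}(c) have finite length.  Reflexive modules over a
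regular local ring of dimension two are free.  Thus for every finite
group, $B(G)$ is a Frobenius algebra that is free of rank $|\Om(G)|$
over $E^0$.  The next result shows that it cannot always be equal to
$E^0BG$.

\begin{theorem}\label{thm-sharp}
 Let $P$ be a finite $p$-group.  Then $\tau\colon E^0BG\to B(G)$ is an
 isomorphism for all $G\leq P$ if and only if all subgroups of $P$ are
 even.
\end{theorem}
\begin{proof}
 One direction is Theorem~\ref{thm-main}(d).  For the other, we may
 assume by induction that $G$ has an even normal subgroup $H$ of index
 $p$.  Put $M=E^0BH$ and $C=G/H$.  By Lemma~\ref{lem-Kriz}, we need
 only show that $M_C$ is free.

 Let $N$ be the kernel of $e_H$ on $E^0BG=B(G)$.  This is the kernel of
 a map between free modules, and $E^0$ has global dimension two, so $N$
 is free.  The sequences~\eqref{eq-wang} and~\eqref{eq-gysin} give a
 surjection $M_C\to N$ whose kernel $N'$ is a quotient of $E^1BG$, and
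 so has finite length.  As $M\to N$ is a split surjection, the
 submodule $(M^\vee)^C=(M_C)^\vee=N^\vee$ is a summand of $M^\vee$.
 The inner product gives an equivariant isomorphism $M\simeq M^\vee$,
 so $M^C$ is a summand of $M$, and so $(1-\sg)M\simeq M/M^C$ is free.
 Thus $M_C$ has projective dimension at most one.  It therefore has
 positive depth, so $N'=0$ and $M_C=N$.
\end{proof}

\begin{corollary}
 If $p$ is odd, then $\tau\colon E^0BG\to B(G)$ fails to be an
 isomorphism for some $p$-subgroup $G$ of $GL_4(\F_p)$.
\end{corollary}
\begin{proof}
 The Sylow subgroup is not even, by~\cite{Kr,KL}.
\end{proof}

\section{Elliptic cohomology}\label{sec-elliptic}

We now let the prime vary.  The idea that equivariant elliptic
cohomology should consist of modular families of graded characters of
centralisers is developed by Devoto~\cite{De}, Baker and
Thomas~\cite{BT} and Ganter~\cite{Ga}.  In Devoto's comparison theorem
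the order of $G$ is inverted.  Here we invert only $6$.

Let $\CM$ be the moduli stack of elliptic curves over $\Z[1/6]$, with
its usual line bundle $\omega$, and put $N=|G|$.  For an elliptic curve
$X$ over an algebraically closed field of characteristic zero, we can
form the set of conjugacy classes of homomorphisms from
$X[N]^*=\Hom(X[N],S^1)$ to $G$.  These sets are the fibres of a finite
\'etale cover $\CY\to\CM_\Q$.

\begin{definition}
 A \emph{Norton system} of weight $w$ is an algebraic section of
 $\omega^w$ over $\CY_\C$.  For $X=\C^\times/q^\Z$, the group $X[N]$
 has a basis consisting of $\zeta=e^{2\pi i/N}$ and $q^{1/N}$.  The
 dual basis identifies homomorphisms $X[N]^*\to G$ with commuting pairs
 $(g,h)$.  A Norton system is thus a family of weakly holomorphic
 modular forms
 \[ f(g,h)=\sum_{j\gg-\infty}f_{h,j}(g)\,q^{j/N}, \]
 which is invariant under conjugation and equivariant for $SL_2(\Z)$.
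 Each $f_{h,j}$ is a class function on $Z(h)$.  We write $\MF_w(G)$ for
 the group of Norton systems of weight $w$ such that
 $f_{h,j}\in R(Z(h))[1/6]$ for all $h$ and $j$.
\end{definition}

Given an oriented elliptic curve $X$ over an $E_\infty$ ring $A$,
Lurie~\cite{Lu} constructs an $A$-algebra $A_X^{BG}$, the tempered
cohomology of $BG$ with respect to the torsion of $X$.  It is natural
in $G$, and we will use the following properties.
\begin{itemize}
 \item[(i)] If $G$ is Abelian with character group $G^*$, then by
  construction $\pi_0A_X^{BG}$ is the ring of functions on
  $\Hom(G^*,X)$.
 \item[(ii)] The construction commutes with base change in $A$.  If
  $\pi_0A$ is Noetherian then each homotopy group of $A_X^{BG}$ is
  finitely generated over it~\cite[Section 4.7]{Lu}.
 \item[(iii)] Suppose that $A$ is rational, or is $K(t)$-local at a
  prime $p$.  Then there is a faithfully flat $A$-algebra $A'$ over
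  which the torsion of $X$ is the direct sum of a constant group $\Xi$
  and the connected $p$-divisible group of $A$ (taken to be zero in the
  rational case).  For any such splitting there is a natural
  equivalence
  \[ A'\ot_AA_X^{BG}\simeq\prod_{[\gamma]}A'\ot_AA^{BZ(\gamma)_+}, \]
  where the product is over conjugacy classes of homomorphisms
  $\gamma\colon\Xi^*\to G$~\cite[Sections 2.5, 2.7, 4.2, 4.3 and
  4.7]{Lu}.
\end{itemize}
By~(ii), these algebras form a quasicoherent sheaf $\CF$ over the
Goerss--Hopkins--Miller sheaf on $\CM$.  We write $\TMF_G[1/6]$ for its
spectrum of global sections.

We call a prime $p\geq 5$ \emph{exceptional} if $G$ has a commuting
pair of $p'$-elements whose centraliser is not even, at the prime $p$
and height two.  This can only happen if $p^4$ divides $|G|$, and it
never happens for symmetric groups.

\begin{theorem}\label{thm-tmf}
 For every finite group $G$ and every $w\in\Z$, there is a natural map
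 \[ \pi_{2w}\TMF_G[1/6]\to\MF_w(G). \]
 Its kernel and cokernel, and the group $\pi_{2w+1}\TMF_G[1/6]$, are
 finite, and their orders are divisible only by exceptional primes.  If
 there are no exceptional primes then $\pi_*\TMF_G[1/6]$ is isomorphic
 to the graded ring $\bigoplus_w\MF_w(G)$.
\end{theorem}

We need two lemmas.  Write $\CF_i$ for the homotopy sheaves of $\CF$,
which are coherent by~(ii).

\begin{lemma}\label{lem-sheaf}
 Over $\CM_\Q$, the sheaf $\CF_0$ is the algebra of functions on $\CY$.
 Away from the supersingular points in exceptional characteristics,
 $\CF_0$ is locally free and $\CF_1$ is zero.
\end{lemma}
\begin{proof}
 In characteristic zero, everything follows from the rational case
 of~(iii) by descent.  Consider a closed point of characteristic $p$
 where the formal group has height $t$.  As $\CM$ is regular, $\CF$ is
 locally a finite module, so it is enough to show that its fibre at
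 this point is concentrated in even degrees.  We apply~(iii) to the
 $K(t)$-localisation of an affine \'etale neighbourhood.  This shows
 that the fibre is even provided that the groups $Z(\gamma)$ are even
 at height $t$.  All finite groups are even at height one, by
 Theorem~\ref{thm-main}(c) for example.  If $t=2$ then $\gamma$ is a
 commuting pair of $p'$-elements, so $Z(\gamma)$ is even unless $p$ is
 exceptional.
\end{proof}

\begin{lemma}\label{lem-Brauer}
 An $L$-valued class function $\phi$ on a finite group $H$ lies in
 $\CO_p\ot R(H)$ if and only if the following holds for every
 $p'$-element $g'\in H$: the function $g''\mapsto\phi(g'g'')$, on the
 $p$-elements of the centraliser $Z_H(g')$, is the restriction of an
 element of $\CO_p\ot R(Z_H(g'))$.
\end{lemma}
\begin{proof}
 This is a form of Brauer's theorem.  The condition holds for any
 character $\psi$ of $H$, because $g'$ acts by a root of unity on each
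 irreducible representation of $Z_H(g')$.  Suppose that it also holds
 for $\phi$.  We have
 \[ \frac{1}{|H|}\sum_{g\in H}\phi(g)\psi(g) =
    \sum_{[g']}\frac{1}{|Z_H(g')|}\sum_{g''}\phi(g'g'')\psi(g'g'').
 \]
 Each term of the outer sum is an inner product of two elements of
 $\Lm_{\CO_p}(Z_H(g'))$ supported where $\bt$ is trivial, so it lies in
 $\CO_p$ by Proposition~\ref{prop-sandwich}.  Thus all the irreducible
 characters occur in $\phi$ with coefficients in $\CO_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tmf}]
 The stack $\CM$ is the quotient of an affine scheme by the
 multiplicative group, so quasicoherent sheaves on it have no higher
 cohomology.  Thus
 $\pi_{2w+i}\TMF_G[1/6]=H^0(\CM;\CF_i\ot\omega^w)$.  By
 Lemma~\ref{lem-sheaf}, the sheaf $\CF_1$ and the kernel and cokernel
 of $\CF_0\to\CF_0^{\vee\vee}$ are supported at finitely many closed
 points, all in exceptional characteristics.  It will therefore suffice
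 to prove that
 \[ H^0(\CM;\CF_0^{\vee\vee}\ot\omega^w)=\MF_w(G), \]
 as subgroups of the space of Norton systems.

 An automorphism $\sg$ of $\C$ with $\sg(\zeta)=\zeta^s$ acts on the
 fibre of $\CY$ over the Tate curve by $(g,h)\mapsto(g^s,h)$.  A Norton
 system is determined by its expansions, so it is defined over $\Q$ if
 and only if $\sg(f_{h,j}(g))=f_{h,j}(g^s)$ for all $\sg$, $h$, $j$ and
 $g$.  This says precisely that $f_{h,j}\in\Q\ot R(Z(h))$.  Let $f$ be
 such a system.  As $\CF_0^{\vee\vee}$ is reflexive and agrees with
 $\CF_0$ in codimension one, $f$ extends over $\CM$ if and only if for
 each $p\geq 5$ it lies in the stalk of $\CF_0\ot\omega^w$ at the
 generic point of $\CM_{\F_p}$.  We must show that this happens if and
 only if $f_{h,j}\in\Z_{(p)}\ot R(Z(h))$ for all $h$ and $j$.

 Let $U\to\CM$ be the \'etale cover classifying embeddings of $\mu_4$
 in an elliptic curve.  This is a smooth affine curve over $\Z[1/6]$
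 with geometrically irreducible fibres, and the Tate curve gives a
 point of it~\cite{KM}.  Let $S$ be the local ring of $U$ at the
 generic point of $U_{\F_p}$, which is a discrete valuation ring, and
 trivialise $\omega$ over $S$.  Let $Q$ be the field obtained from
 $S[1/p]$ by adjoining the $N$-torsion points, so that each $f(g,h)$
 becomes an element of $Q$.  Expansion at the Tate curve embeds $Q$ in
 the field of fractions of $\Z_{(p)}[\zeta](\!(q^{1/N})\!)$.  A prime
 of $\Z[\zeta]$ over $p$ now gives a valuation $v$ on $Q$, where the
 valuation of a series is the least valuation of its coefficients.  The
 ring of $v$ dominates $S$, by the $q$-expansion principle.  The
 $N$-torsion points that reduce to zero at $v$ form the $p$-primary
 part of the group generated by $\zeta$.

 Next, choose a supersingular point of $U$ over $\overline{\F}_p$, and
 let $E$ be the corresponding Morava $E$-theory of height two.  We have
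 a local inclusion $S\to E^0_{(p)}$.  As $Q$ is Galois over $S[1/p]$,
 we can extend this to an embedding $Q\to L$ under which $\CO_p$
 induces $v$.  We can then choose $\Tht_1$ to contain the $p$-primary
 part of the point $q^{1/N}$, and $z$ to agree with the first dual
 basis element.  With these choices, the variables $g_1$ and $g_2$ in
 Definition~\ref{defn-B} are the $p$-parts of $g$ and $h$.

 Let $P$ be the stalk of $\CF_0$ over $S$, which is a free $S$-module.
 Property~(iii), with $A'=A=E$, gives
 \[ \CO_p\ot_SP = \prod_{[g',h']}\CO_p\ot_{E^0}E^0BZ(g',h'), \]
 where $(g',h')$ runs over the conjugacy classes of commuting pairs of
 $p'$-elements.  The map from the left hand side to functions of
 commuting pairs is given on each factor by $\tau$.  Indeed, by
 naturality it is enough to check this for Abelian groups, where by~(i)
 both maps are given by evaluation at the points of $\Hom(G^*,X)$.
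 Using Corollary~\ref{cor-local} and Proposition~\ref{prop-torsion} we
 obtain
 \[ \CO_p\ot_SP = \prod_{[g',h']}\Lm_{\CO_p}(Z(g',h')). \]
 Because $P$ is free and $\CO_p\cap S[1/p]=S$, we have $f\in P$ if and
 only if $f$ lies in this product.  Explicitly, this means that for
 every $h$ and every $p'$-element $g'$ of $Z(h)$, the function
 $g''\mapsto f(g'g'',h)$ on the $p$-elements of $Z(g',h)$ is the
 restriction of an $\CO_p$-linear combination of characters.  By
 Lemma~\ref{lem-Brauer}, it is equivalent to say that
 $f(-,h)\in\CO_p\ot R(Z(h))$ for all $h$.  The coefficient of an
 irreducible character $\psi$ in $f(-,h)$ has expansion
 $\sum_jm_jq^{j/N}$, where $m_j\in\Q$ is the coefficient of $\psi$ in
 $f_{h,j}$.  By the definition of $v$, it lies in $\CO_p$ if and only
 if all the numbers $m_j$ lie in $\Z_{(p)}$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} A.~Baker and C.~B. Thomas.
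Classifying spaces, Virasoro equivariant bundles, elliptic cohomology
and Moonshine. Preprint, University of Glasgow.

\bibitem{BS} T.~Barthel and N.~Stapleton.
Centralizers in good groups are good.
\emph{Algebr. Geom. Topol.}, 16:1453--1472, 2016.

\bibitem{CS} T.~Chang and T.~Skjelbred.
The topological Schur lemma and related results.
\emph{Ann. of Math.}, 100:307--321, 1974.

\bibitem{De} J.~A. Devoto.
Equivariant elliptic homology and finite groups.
\emph{Michigan Math. J.}, 43:3--32, 1996.

\bibitem{Ga} N.~Ganter.
Hecke operators in equivariant elliptic cohomology and generalized
Moonshine. arXiv:0706.2898.

\bibitem{GS} J.~P.~C. Greenlees and N.~P. Strickland.
Varieties and local cohomology for chromatic group cohomology rings.
\emph{Topology}, 38:1093--1139, 1999.

\bibitem{HKR} M.~J. Hopkins, N.~J. Kuhn and D.~C. Ravenel.
Generalized group characters and complex oriented cohomology theories.
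\emph{J. Amer. Math. Soc.}, 13:553--594, 2000.

\bibitem{HS} M.~Hovey and N.~P. Strickland.
Morava $K$-theories and localisation.
\emph{Mem. Amer. Math. Soc.}, 139(666), 1999.

\bibitem{Hu} J.~Hunton.
The Morava $K$-theories of wreath products.
\emph{Math. Proc. Cambridge Philos. Soc.}, 107:309--318, 1990.

\bibitem{KM} N.~M. Katz and B.~Mazur.
\emph{Arithmetic Moduli of Elliptic Curves}.
Princeton University Press, 1985.

\bibitem{Kr} I.~Kriz.
Morava $K$-theory of classifying spaces: some calculations.
\emph{Topology}, 36:1247--1273, 1997.

\bibitem{KL} I.~Kriz and K.~P. Lee.
Odd-degree elements in the Morava $K(n)$ cohomology of finite groups.
\emph{Topology Appl.}, 103:229--241, 2000.

\bibitem{Lu} J.~Lurie.
Elliptic cohomology III: Tempered cohomology. Preprint, 2019.

\bibitem{Sch} B.~Schuster.
Morava $K$-theory of groups of order 32.
\emph{Algebr. Geom. Topol.}, 11:503--521, 2011.

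\bibitem{Sta} N.~Stapleton.
Transchromatic generalized character maps.
\emph{Algebr. Geom. Topol.}, 13:171--203, 2013.

\bibitem{StDual} N.~P. Strickland.
$K(n)$-local duality for finite groups and groupoids.
\emph{Topology}, 39:733--772, 2000.

\bibitem{StChern} N.~P. Strickland.
Chern approximations for generalised group cohomology.
\emph{Topology}, 40:1167--1216, 2001. arXiv:math/9906111.

\bibitem{Ta} M.~Tanabe.
On Morava $K$-theories of Chevalley groups.
\emph{Amer. J. Math.}, 117:263--278, 1995.

\bibitem{TY} M.~Tezuka and N.~Yagita.
Cohomology of finite groups and Brown--Peterson cohomology, I and II.
In \emph{Lecture Notes in Math.}, volumes 1370 and 1418. Springer, 1989
and 1990.

\end{thebibliography}

\end{document}
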